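\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[left=3.5cm,right=3.5cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{definition*}{Definition}
\newtheorem*{corollary*}{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[theorem]
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem*{remarks}{Remarks}

\newcommand{\step}[2]{\par\medskip\noindent\textbf{Step #1.} \emph{#2}\par\smallskip}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\fg}{\mathfrak{g}}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\cl}{cl}
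\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\stp}{stp}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Lie}{Lie}

\title{The Cherlin-Zilber conjecture in Zariski structures\\ \Large (Doing without presmoothness)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}\footnotesize
\textbf{Abstract.} For essentially uncountable Noetherian Zariski structures of any dimension, with no presmoothness assumption, we prove \textbullet~Zilber's trichotomy and \textbullet~the Cherlin-Zilber conjecture. Semisimple groups definable in such structures therefore have a Lie ring.
\end{quote}

\begin{center}
\S~\ref{S:intro}.~Introduction\quad---\quad
\S~\ref{S:general}.~Generalities\quad---\quad
\S~\ref{S:proofs}.~Proofs\quad---\quad
\S~\ref{S:questions}.~Questions
\end{center}

\section{Introduction}\label{S:intro}

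We begin with the statement. A Zariski structure is a set whose powers carry Noetherian topologies and a dimension, behaving like those of a possibly singular algebraic variety; the axioms are in \S~\ref{s:axioms}. Throughout, \emph{definable} means interpretable with parameters.

\begin{theorem*}
Let $M$ be a Zariski structure, of any dimension and not assumed presmooth.
\begin{itemize}
\item Every definable strongly minimal set is either locally modular, or non-orthogonal to a definable algebraically closed field. Every infinite definable field is pure.
\item Every infinite simple definable group is definably isomorphic to an algebraic group over a definable algebraically closed field.
\end{itemize}
\end{theorem*}

The first item is the Hrushovski-Zilber theorem \cite{HZ96} with two of its hypotheses removed: dimension one, and presmoothness. It takes up most of the paper.

The second item is the Cherlin-Zilber conjecture for groups definable in Zariski structures. At the end of their paper on simple Lie rings, Deloro and Tindzogho Ntsiri record the conjecture as open for groups definable in Zariski geometries \cite[\S~4]{DT24}. They ask whether one can attach Lie rings to such groups, as a way towards a proof. We go in the opposite direction: algebraicity comes first, and for semisimple groups the Lie ring follows (\S~\ref{s:groups}).

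\subsection{Zariski structures}\label{s:axioms}

\paragraph{The axioms.}
A subset of a topological space is \emph{constructible} if it is a Boolean combination of closed sets. A \emph{Zariski structure} is a set $M$, with a Noetherian topology on each $M^n$ and a function $\dim$ from non-empty constructible sets to $\mathbb{N}$, such that:
\begin{enumerate}[label=(Z\arabic*)]
\item\label{Z1} the diagonal of $M^2$ is closed, and every map $M^n\to M^m$ whose coordinates are projections or constants is continuous;
\item\label{Z2} projections of constructible sets are constructible;
\item\label{Z3} points have dimension $0$; one has $\dim(S\cup S')=\max(\dim S,\dim S')$; and a proper, relatively closed subset of an irreducible, locally closed set has smaller dimension;
\item\label{Z4} if $S$ is irreducible and locally closed and $\pi$ is a coordinate projection, then every non-empty fibre of $\pi_{|S}$ has dimension at least $\dim S-\dim\pi(S)$, with equality over a non-empty, relatively open subset of $\pi(S)$;
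\item\label{Z5} a closed set which is the union of countably many closed sets is the union of finitely many of them.
\end{enumerate}
These are the Noetherian Zariski structures of \cite[\S~3.1]{Zil10}; see also \cite[\S~2.1]{EZ23}. Axiom~\ref{Z4} combines the addition formula (AF) and the fibre condition (FC). Axiom~\ref{Z5} is essential uncountability (EU), the usual assumption for passing to elementary extensions. We use it for nothing else.

\paragraph{Presmoothness.}
One calls $M$ \emph{presmooth} if it satisfies the \emph{dimension theorem}: for irreducible closed $S,S'\subseteq M^n$, every component of $S\cap S'$ has dimension at least $\dim S+\dim S'-\dim M^n$. The name \emph{Zariski geometry} is normally reserved for this case.

Every variety over an uncountable algebraically closed field is a Zariski structure, but presmoothness may fail. For instance, the three-dimensional cone $xy=zw$ contains two planes meeting in a single point. For varieties one simply deletes the singular locus. The axioms provide no such locus. Even when $M$ is presmooth, they do not say that its closed subsets or its quotients are presmooth anywhere, and this is where strongly minimal sets and groups are found.

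\subsection{Algebraicity in model theory}

\paragraph{Two conjectures.}
Zilber conjectured that a strongly minimal set is trivial, or locally modular and governed by an abelian group, or else interprets a field. Hrushovski refuted this \cite{Hru93}. Cherlin and Zilber conjectured that infinite simple groups of finite Morley rank are algebraic. This remains open; see \cite{Ten26} for a recent account.

\paragraph{Earlier work.}
Hrushovski and Zilber proved the trichotomy for one-dimensional presmooth structures \cite{HZ96}. Their field is \emph{pure}, meaning that all definable subsets of its powers are constructible in the sense of algebraic geometry. Algebraicity of simple groups definable in those structures follows. A higher-dimensional version is stated in \cite{HZ93} for geometries carrying a sufficiently rich family of curves.

For groups, Junker showed, with axioms of his own, that a simple \emph{smooth} Zariski group interprets an algebraically closed field \cite{Jun99}. The classification results of \cite[Chapter~4]{Zil10}, including those on groups, start from a presmooth curve. There are variants of the Hrushovski-Zilber theorem for minimal types \cite{Hru96} and for quasiminimal classes \cite{Kan15}. Each of these results assumes some form of the dimension theorem.

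\paragraph{Our results.}
We show that enough of the dimension theorem follows from the other axioms.
\begin{itemize}
\item Every irreducible closed set satisfies it at its generic points (Theorem~\ref{t:generic}).
\item Every non-trivial strongly minimal set is non-orthogonal to one which can be topologised so as to satisfy it everywhere (Theorem~\ref{t:curve}).
\end{itemize}
Then \cite{HZ96} applies and gives the trichotomy (Theorem~\ref{t:trichotomy}). The passage to fields and groups (Theorem~\ref{t:groups}) follows standard lines. It shows more generally that connected definable groups are nilpotent-by-algebraic.

The geometric input is the inequality in~\ref{Z4}. Since it is imposed on locally closed sets, it controls every component of every fibre. This is a real hypothesis, and we claim nothing about arbitrary groups of finite Morley rank.

Several ideas are borrowed. The formulation of the dimension theorem by specialisations, and the removal of ramification points, come from \cite{HZ96,Zil10}. Tuples whose coordinates are separately generic are central in work on the restricted trichotomy \cite{Cas24,CHY24}. Moving special points into generic position goes back to Weil's group chunks \cite{Wei55}; here it has to be done without a group.

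\section{Notation, facts, lemmas}\label{S:general}

We set up loci and dimensions in \S~\ref{s:notation} and list the quoted results in \S~\ref{s:facts}. In \S~\ref{s:lemmas} we prove a descent lemma, which will be applied twice.

\subsection{Notation; loci and dimension}\label{s:notation}

View $M$ as a first-order structure with one predicate for each closed set. For $C$ a subset of a product, $C_b$ denotes its fibre over $b$.

\begin{fact}[{\cite[\S\S~3.2 and 3.5.3]{Zil10}}]\label{f:extension}
A Zariski structure $M$ eliminates quantifiers and has finite Morley rank. Let $\bM\succeq M$. Declare closed the sets $C_b$, where $C$ is a closed relation of $M$ and $b$ is a tuple from $\bM$. Extend $\dim$ using the formulas which define the dimension of fibres in $M$. Then the topologies on the $\bM^n$ are Noetherian, and \ref{Z1}--\ref{Z4} hold in $\bM$.
\end{fact}

From now on $\bM$ is a monster model. Parameter sets and models are small, contain $M$, and may include imaginaries; $\acl$ and $\dcl$ are taken in $\bM^{\mathrm{eq}}$.
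\begin{itemize}
\item Automorphisms preserve the topologies. So the closure of an $A$-definable subset of $\bM^n$ is $A$-definable, and its irreducible components are $\acl(A)$-definable. By~\ref{Z3}, taking the closure preserves dimension.
\item For a real tuple $a$, the \emph{locus} $\loc(a/A)$ is the least closed, $A$-definable set containing $a$. We put $\dim(a/A)=\dim\loc(a/A)$.
\item If $A=\acl(A)$, then $\loc(a/A)$ is irreducible and determines $\tp(a/A)$.
\item If $S$ is irreducible, closed and $A$-definable, a point $a$ with $\loc(a/A)=S$ is called \emph{generic in $S$ over $A$}. Such points exist by saturation.
\item A product of irreducible closed sets is irreducible, and dimensions add.
\end{itemize}

The next lemma is routine. We need it because imaginaries need not be eliminated.

\begin{lemma}\label{l:dim}
Dimension extends to imaginary tuples in such a way that:
\begin{enumerate}[(i)]
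\item $\dim(y,z/A)=\dim(y/Az)+\dim(z/A)$;
\item for $A\subseteq B$ one has $\dim(y/B)\leq\dim(y/A)$, with equality iff $y$ is independent from $B$ over $A$, in the sense of forking;
\item $\dim(y/A)\geq 0$, with equality iff $y\in\acl(A)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For real tuples, (i) is the generic equality in~\ref{Z4}. Moreover the global generic type of $\loc(a/\acl A)$ is $\acl(A)$-invariant, so it is the non-forking extension of $\stp(a/A)$. This gives (ii) for real tuples.

For imaginary $y$, choose a real $a$ with $y\in\dcl(a)$ and put
\[\dim(y/A)=\dim(a/A)-\dim(a/Ay).\]
Replacing $a$ by $(a,b)$ adds $\dim(b/Aa)$ to both terms, so the choice is irrelevant. Using a single $a$ for both $y$ and $z$ gives (i). For (ii), take $a$ independent from $B$ over $Ay$. Then $\dim(y/A)-\dim(y/B)=\dim(a/A)-\dim(a/B)$, and $a$ is independent from $B$ over $A$ iff $y$ is. Finally (iii) is the case $B=Ay$.
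\end{proof}

In particular, let $D$ be a strongly minimal set whose generic type has dimension $\delta$. Then tuples from $D$ satisfy $\dim=\delta\cdot\rk$, where $\rk$ is Morley rank.

\subsection{Facts from geometric model theory}\label{s:facts}

By a \emph{Zariski curve} we mean a Zariski geometry in the sense of \cite{HZ96}. This is an infinite set $Y$, with Noetherian topologies on its powers, satisfying \ref{Z1}, \ref{Z2} and:
\begin{enumerate}[label=(C\arabic*)]
\item\label{C1} $Y$ is irreducible, and for closed $C\subseteq Y^n\times Y$ the fibres $C_a\neq Y$ have bounded finite size;
\item\label{C2} $Y^n$ has Krull dimension $n$; and if $C\subseteq Y^n$ is closed and irreducible of Krull dimension $r$, then every component of $C\cap\{y_i=y_j\}$ has Krull dimension at least $r-1$.
\end{enumerate}

\begin{fact}[{Hrushovski-Zilber; \cite[Theorem~B]{HZ96}, see also \cite{Mar98}}]\label{f:HZ}
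A Zariski curve $Y$, with a predicate for each closed set, is strongly minimal. If it is not locally modular, then it interprets an algebraically closed field $\bK$ such that every subset of $\bK^n$ definable in $Y$ is constructible.
\end{fact}

Two strongly minimal sets are \emph{non-orthogonal} if there is an infinite, definable, finite-to-finite relation between them. This is an equivalence relation, and it preserves local modularity. A strongly minimal set is \emph{non-trivial} if, over some parameters, it contains a \emph{triangle}: three generic, pairwise independent elements, each algebraic over the other two. Trivial sets are locally modular. A definable set is \emph{$D$-internal} if it is the image of a definable subset of some $D^n$ under a definable map. See \cite{Pil96} for these notions and for canonical bases.

\begin{fact}\label{f:groups}
Work in a saturated structure of finite Morley rank.
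\begin{enumerate}[(i)]
\item Every definable subset of a group is a finite union of indecomposable ones. A family of indecomposable definable sets containing $1$ generates a definable, connected subgroup, which is a product of finitely many of these sets and their inverses \cite[\S~5.4]{BN94}.
\item A connected group internal to a locally modular strongly minimal set is one-based, hence abelian \cite{HP87,Pil96}.
\item If the generic type of a connected group $V$ is non-orthogonal to a strongly minimal set $D$, then $V/V_0$ is $D$-internal for some proper, definable, normal subgroup $V_0$ (Hrushovski; \cite[\S~3.1]{Wag97}).
\item Let $\bK$ be a pure algebraically closed field. Every $\bK$-internal group is definably isomorphic to an algebraic group over $\bK$, and every infinite $\bK$-internal field is definably isomorphic to $\bK$ \cite[Theorems~4.13 and~4.15]{Poi01}.
\end{enumerate}
\end{fact}

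The descending chain condition and other basic properties of groups of finite Morley rank \cite{BN94} are used freely.

\subsection{General lemmas}\label{s:lemmas}

Fix a model $N$. \emph{In this subsection, types, dimension, independence and definability are over $N$.} We write $x\equiv x'$ for equality of types. We shall handle sets which are only type-definable, and for them specialisations are more convenient than topologies.

\begin{definition*}
Let $X$ be a type-definable set. A \emph{specialisation} on $X$ is a preorder $\to$ on each $X^n$, such that $x\to x'$ depends only on the two types $\tp(x)$ and $\tp(x')$, and:
\begin{enumerate}[label=\upshape(R\arabic*)]
\item\label{R1} if $x\to x'$, then $(x_{i_1},\dots,x_{i_m})\to(x'_{i_1},\dots,x'_{i_m})$ for any indices, and $x_i=x_j$ implies $x'_i=x'_j$;
\item\label{R2} the set $\cl(x)=\{x': x\to x'\}$ is relatively definable in $X^n$;
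\item\label{R3} if $x\to x'$, then $x\equiv x'$ or $\dim x'<\dim x$;
\item\label{R4} if $x\to x'$ and $w\to w'$ with $x$ and $w$ independent, then $(x,w)\to(x',w')$.
\end{enumerate}
We call $X$, with its specialisation, \emph{$d$-regular} if in addition:
\begin{enumerate}[label=\upshape(R\arabic*),start=5]
\item\label{R5} if $x\to x'$ and $x'_i=x'_j$, then there is $x''$ with $x\to x''\to x'$, $x''_i=x''_j$, and $\dim x''\geq\dim x-d$.
\end{enumerate}
\end{definition*}

For $F\subseteq X^n$ let $\cl(F)=\bigcup_{x\in F}\cl(x)$.

\begin{lemma}\label{l:closure}
If $F\subseteq X^n$ is type-definable, then $\cl(F)$ is the union of finitely many sets $\cl(x)$ with $x\in F$. In particular it is relatively definable.
\end{lemma}
\begin{proof}
By~\ref{R2} and compactness, finitely many of these sets cover $F$. By transitivity they cover $\cl(F)$.
\end{proof}

\begin{lemma}[`descent']\label{l:descent}
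Let $X$ be $d$-regular, $f$ be a definable map on $X$, and $Y=f(X)$. Let $E=\{(x,u)\in X^2: f(x)=f(u)\}$. Suppose that for some integer $e$:
\begin{enumerate}[(a)]
\item $\dim(x/f(x))\leq e$ for all $x\in X$;
\item $\cl(E)=E$;
\item every element of $E$ is a specialisation of an element of $E$ of dimension at least $d+e$.
\end{enumerate}
For $y,y'\in Y^n$, write $y\to y'$ if $x\to x'$ for some lifts $x,x'\in X^n$ of $y,y'$. Then $Y$ is $(d-e)$-regular. Moreover every point of $Y$ is a specialisation of a point of dimension at least $d-e$.
\end{lemma}
\begin{proof}
The point is that the lift of $y'$ can be prescribed.

\step{1}{Let $x\to x'$ in $X^n$, and let $u'\in X$ satisfy $f(u')=f(x'_i)$. Then there is $u\in X$ with $f(u)=f(x_i)$, $\dim(u/x)=e$, and $(x,u)\to(x',u')$.}

By (c) there is $(v,w)\in E$ of dimension at least $d+e$ with $(v,w)\to(x'_i,u')$. Only its type matters, so take it independent from $x$. By~\ref{R4}, $(x,v,w)\to(x',x'_i,u')$. By~\ref{R5} there is an intermediate tuple $(x'',x''_i,u'')$ with
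\[\dim(x'',u'')\geq\dim x+(d+e)-d=\dim x+e.\]
By (b) we have $f(u'')=f(x''_i)$, so $\dim(u''/x'')\leq e$ by (a). Hence $\dim x''\geq\dim x$. As $x\to x''$, axiom~\ref{R3} gives $x''\equiv x$, and then $\dim(u''/x'')=e$. An automorphism over $N$ taking $x''$ to $x$ takes $u''$ to the required $u$.

\step{2}{Let $y\to y'$ in $Y^n$ and let $x'$ be any lift of $y'$. Then there is a lift $x$ of $y$ with $x\to x'$ and $\dim x=\dim y+ne$.}

Start with lifts $z\to z'$ and apply Step~1 once for each coordinate. This gives a lift $x$ of $y$ with $(z,x)\to(z',x')$ and $\dim(x/z)=ne$. So $\dim(x/y)\geq ne$, and equality holds by (a).

\step{3}{Verification of the axioms.}

The relation on $Y^n$ is reflexive and depends only on types. It is transitive by Step~2. Axiom~\ref{R1} is inherited, using (b) for the clause on equalities.

For~\ref{R2}, let $F=\{x\in X^n: f(x)\equiv y\}$. By Step~2, the preimage of $\cl(y)$ in $X^n$ is $\cl(F)$, which is relatively definable by Lemma~\ref{l:closure}. So both $\cl(y)$ and $Y^n\setminus\cl(y)$ are images of type-definable sets, hence type-definable. By compactness $\cl(y)$ is relatively definable.

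For~\ref{R3}, let $y\to y'$. Step~2 applied to $y'\to y'$ gives a lift $x'$ of dimension $\dim y'+ne$. Applied again, it gives a lift $x\to x'$ of $y$ of dimension $\dim y+ne$. If $\dim y'\geq\dim y$, then $x\equiv x'$ and so $y\equiv y'$.

For~\ref{R4}, let $y\to y'$ and $v\to v'$ with $y,v$ independent. Take lifts $x\to x'$ and $w\to w'$, and replace $x,w$ by independent realisations of their types. Then $(x,w)\to(x',w')$. By stationarity over $N$ we have $(f(x),f(w))\equiv(y,v)$.

For~\ref{R5}, let $y\to y'$ with $y'_i=y'_j$ and $i\neq j$. Choose a lift $x'$ with $x'_i=x'_j$, then $x$ by Step~2, then $x''$ by~\ref{R5} in $X$. Let $y''=f(x'')$, so that $y\to y''\to y'$ and $y''_i=y''_j$. Two coordinates of $x''$ agree, so $\dim(x''/y'')\leq(n-1)e$. Therefore
\[\dim y''\geq(\dim y+ne-d)-(n-1)e=\dim y-(d-e).\]

Last, let $x'\in X$, and take $(v,w)\to(x',x')$ as in (c). Then $f(v)\to f(x')$, and $\dim f(v)\geq\dim(v,w)-2e\geq d-e$.
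\end{proof}

\section{The proofs}\label{S:proofs}

We prove the dimension theorem at generic points in \S~\ref{s:generic}, and use it to build Zariski curves in \S~\ref{s:curve}. The trichotomy is in \S~\ref{s:trichotomy}. Fields, groups and Lie rings are in \S~\ref{s:groups}.

\subsection{Generic points}\label{s:generic}

\begin{theorem}\label{t:generic}
Let $V\subseteq\bM^k$ be irreducible, closed and definable over a model $M_0$. Let $P$ be the set of its generic points over $M_0$. Let $S\subseteq V^n$ be irreducible and closed, with arbitrary parameters, and let $\Delta=\{x\in V^n: x_i=x_j\}$. Then every component of $S\cap\Delta$ which meets $P^n$ has dimension at least $\dim S-\dim V$.
\end{theorem}

Points of $P^n$ are generic only coordinate by coordinate, and only over $M_0$. They may well be algebraic over the parameters of $S$.

\begin{proposition}[`semicontinuity']\label{p:sc}
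Let $S$ be irreducible and closed, and $\pi$ be a projection. Then every irreducible component of every fibre of $\pi_{|S}$ has dimension at least $\dim S-\dim\pi(S)$.
\end{proposition}
\begin{proof}
Let $W$ be a component of a fibre and $W'$ be the union of the other components of that fibre. Then $S\setminus W'$ is irreducible and locally closed, of dimension $\dim S$. Its projection lies in $\pi(S)$, and $W\setminus W'$ is one of its non-empty fibres. Apply~\ref{Z4}.
\end{proof}

The idea for Theorem~\ref{t:generic} is to impose $x_i=x_j$ by imposing $x_i=a$ and $x_j=a$. This costs $2\dim V$ dimensions. When $a$ is generic, letting it vary gives back $\dim V$ of them. The parameters of $S$ must be allowed to vary along with $a$.

\begin{proof}[Proof of Theorem~\ref{t:generic}]
Let $d=\dim V$ and assume $(i,j)=(1,2)$. Let $W$ be a component of $S\cap\Delta$ meeting $P^n$. Take $(a,a,w)$ generic in $W$ over a model containing $M_0$ and the parameters of $S$. This point lies on no other component. Also $a\in P$: otherwise the first coordinate would lie in a proper, $M_0$-definable, closed subset of $V$ throughout $W$.

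\step{1}{Releasing the parameters.}

Write $S=C_b$ with $C$ a closed relation of $M$. Let $s$ be generic in $S$ over $M_0b$, and let $T=\loc(s,b/M_0)$. Then $T\subseteq C$. On the other hand $T_b$ is closed, $M_0b$-definable, and contains $s$. Hence
\[T_b=S\quad\text{and}\quad\dim T=\dim S+\dim(b/M_0).\]
In particular $(a,a,w,b)\in T$.

\step{2}{There is an irreducible closed $T'\subseteq T$ through $(a,a,w,b)$, on which $x_1=x_2$, with $\dim T'\geq\dim T-d$.}

The projection of $T$ to $(x_1,x_2)$ lies in $V^2$. Let $U$ be a component of the fibre $T_{(a,a)}$ containing $(w,b)$. By semicontinuity, $\dim U\geq\dim T-2d$. Let $u$ be generic in $U$ over $\acl(M_0a)$, and put $T'=\loc(a,a,u/M_0)$. Since $a\in P$,
\[\dim T'=d+\dim U\geq\dim T-d.\]
The fibre $T'_{(a,a)}$ is closed, $M_0a$-definable, and contains $u$. So it contains $U$, and $(a,a,w,b)\in T'$.

\step{3}{Fixing the parameters again.}

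The projection of $T'$ to the last coordinates lies in $\loc(b/M_0)$. By semicontinuity, a component of $T'_b$ through $(a,a,w)$ has dimension at least
\[\dim T'-\dim(b/M_0)\geq\dim S-d.\]
It is an irreducible subset of $S\cap\Delta$ containing $(a,a,w)$, so it lies in $W$.
\end{proof}

\subsection{Zariski curves}\label{s:curve}

\begin{theorem}\label{t:curve}
Let $D$ be a non-trivial strongly minimal set definable in $\bM$. For every sufficiently large model $N$, there is an $N$-definable strongly minimal set $Y$, non-orthogonal to $D$, such that $Y(N)$ carries the structure of a Zariski curve. Its constructible sets are exactly the traces of the $N$-definable subsets of the powers of $Y$.
\end{theorem}

\paragraph{The main idea.}
Two obstacles separate Theorem~\ref{t:generic} from this statement. First, $D$ may be imaginary, in which case it comes with no topology. We shall obtain its generic part as a quotient of a set $P$ as in Theorem~\ref{t:generic}.

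Second, the generic part omits infinitely many points of $D$, so it is not definable. We do not try to control any given topology at the missing points. Instead we use non-triviality to encode almost every point, generic or not, by a tuple of generic ones, and we read the topology off these tuples. Both operations are instances of Lemma~\ref{l:descent}.

\paragraph{The setting.}
Fix a model $M_0$ over which $D$ is definable and contains a triangle $(a,b,t)$. Let
\[D^*=D\setminus D(M_0)\]
be the set of generic elements of $D$ over $M_0$, and let $\delta>0$ be their dimension over $M_0$. Proposition~\ref{p:Dstar} deals with the first obstacle, and Propositions~\ref{p:cover} and~\ref{p:Y} with the second. Proposition~\ref{p:topology} returns to topologies.

\begin{proposition}\label{p:Dstar}
Over any model $N\supseteq M_0$, the set $D^*$ carries a $\delta$-regular specialisation.
\end{proposition}
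\begin{proof}
An element of $D^*$ is the image of a real tuple under an $M_0$-definable map $f$. Let $V$ be the locus of that tuple over $M_0$, and $P$ be the set of generic points of $V$ over $M_0$. Then $f(P)=D^*$. Let $d=\dim V$ and $e=d-\delta$, so that $\dim(x/M_0f(x))=e$ for all $x\in P$.

For $x,x'\in P^n$, write $x\to x'$ if $x'\in\loc(x/N)$.

\step{1}{$P$ is $d$-regular.}

Axioms \ref{R1}--\ref{R3} are clear. If $x$ and $w$ are independent over $N$, then comparing dimensions gives $\loc(x,w/N)=\loc(x/N)\times\loc(w/N)$. This is~\ref{R4}.

Suppose $x\to x'$ and $x'_i=x'_j$. Let $W$ be a component of $\loc(x/N)\cap\Delta$ through $x'$, and $x''$ be generic in $W$ over $N$. Since $W$ meets $P^n$, we have $x''\in P^n$. Now $x\to x''\to x'$, and Theorem~\ref{t:generic} gives the inequality in~\ref{R5}.

\medskip
It remains to check the hypotheses of Lemma~\ref{l:descent} for $f$; let $E\subseteq P^2$ be as there. Hypothesis (a) holds by the choice of $e$.

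\step{2}{Hypothesis (b) holds.}

Let $(x,u)\in E$ and $(x,u)\to(x',u')$. Then $(x',u')$ lies in $W=\loc(x,u/M_0)$. Choose $v\in P$ with $f(v)=f(x')$, independent from $u'$ over $M_0f(x')$. Then
\[\dim(v,u'/M_0)\geq d+e.\]
Take a component of the fibre $W_{x'}$ through $u'$, and let $u''$ be generic in it over $\acl(M_0x'v)$. By semicontinuity this component has dimension at least $\dim W-d$. So $\dim(x',u''/M_0)\geq\dim W$, and $(x',u'')$ has the same type as $(x,u)$ over $M_0$. Thus $u''\in P$ and $f(u'')=f(x')=f(v)$, which gives
\[\dim(v,u''/M_0)\leq d+e.\]
By genericity of $u''$, the pair $(v,u')$ lies in $\loc(v,u''/M_0)$. The two inequalities now force $(v,u')$ and $(v,u'')$ to have the same type over $M_0$. Hence $f(u')=f(v)=f(x')$.

\step{3}{Hypothesis (c) holds.}

Let $(x',u')\in E$ and $A=\acl(M_0f(x'))$. The set $\loc(u'/A)$ is irreducible of dimension $e$; let $u$ be generic in it over $Ax'$. Then $u$ and $u'$ have the same type over $A$, so $(x',u)\in E$. The set $W=\loc(x',u/M_0)$ has dimension $d+e$ and contains $(x',u')$. A generic point of $W$ over $N$ therefore lies in $E$, has dimension $d+e$ over $N$, and specialises to $(x',u')$.

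\medskip
By Lemma~\ref{l:descent}, $D^*$ is $(d-e)$-regular, and $d-e=\delta$.
\end{proof}

\paragraph{Reaching the special points.}
The next proposition is the only place where non-triviality is used.

\begin{proposition}\label{p:cover}
There are a strongly minimal set $D'$, a definable set $C\subseteq D^k$ and a definable map $g\colon C\to D'$ such that:
\begin{itemize}
\item both $g$ and the first projection $p\colon C\to D$ have finite fibres;
\item $g(C\cap(D^*)^k)$ is cofinite in $D'$.
\end{itemize}
\end{proposition}
\begin{proof}
\emph{In this proof we work over $M_0$.} Let $c$ be the canonical base of $\stp(a,t/b)$. It is a single imaginary since the theory is totally transcendental, and $c\in\acl(b)$. Conversely, $b$ is algebraic over $(a,t)$ and independent from $(a,t)$ over $c$, so $b\in\acl(c)$. Hence $c$ is generic in an $M_0$-definable strongly minimal set $D'$.

Take an initial segment $(a_i,t_i)_{i\leq m}$ of a Morley sequence of $\stp(a,t/b)$, long enough that $c=h(\bar a,\bar t)$ for an $M_0$-definable map $h$. Then $c$ is independent from $\bar t$. For each $i$, each of $a_i,c,t_i$ is algebraic over the other two. So there is a formula $\theta(\bar x,z,\bar s)$ in $\tp(\bar a,c,\bar t)$ which implies:
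\begin{itemize}
\item $\bar x\in D^m$, $z\in D'$, and $z=h(\bar x,\bar s)$;
\item for each $i$, each of $x_i,z,s_i$ is algebraic over the other two.
\end{itemize}
Let $\bar t'$ be a conjugate of $\bar t$ independent from $\bar t$. For $\bar s\in\{\bar t,\bar t'\}$ put
\[C(\bar s)=\{(\bar x,s_1):\exists z\,\theta(\bar x,z,\bar s)\}\subseteq D^{m+1},\qquad g(\bar x,s_1)=h(\bar x,\bar s).\]
Let $k=m+1$ and $C=C(\bar t)\cup C(\bar t')$. The last coordinate lies in $D^*$, and serves only to make this union disjoint. By the choice of $\theta$, both $g$ and $p$ have finite fibres.

The set $g(C(\bar t))$ is $\bar t$-definable and contains $c$, so it is cofinite in $D'$. By conjugacy, so is $g(C(\bar t'))$. Let $z$ lie in both, and suppose that $z$ has no preimage in $(D^*)^k$. Then $\theta(\bar x,z,\bar t)$ holds for some $\bar x$ with a coordinate $x_i\in M_0$. So $z$ is interalgebraic with $t_i$, whence $z\in\acl(\bar t)\setminus M_0$. In the same way $z\in\acl(\bar t')$. This contradicts the independence of $\bar t$ and $\bar t'$.
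\end{proof}

Notice that $D'$ is non-orthogonal to $D$, and that its generic type has dimension $\delta$. Let $N$ be any model containing $M_0$, $\bar t$ and $\bar t'$. \emph{For the rest of \S~\ref{s:curve} we work over $N$.} The set $D^*$ keeps its meaning.

\begin{proposition}\label{p:Y}
Some cofinite, definable $Y\subseteq D'$ carries a $\delta$-regular specialisation for which generic points specialise to all points.
\end{proposition}
\begin{proof}
Let $X_0=C\cap(D^*)^k$. Its points have dimension $0$ or $\delta$. Viewing $X_0^n$ inside $(D^*)^{kn}$, we get a specialisation on $X_0$ from Proposition~\ref{p:Dstar}. We must remove finitely many points before applying Lemma~\ref{l:descent}.

\step{1}{Removing the bad points.}

Consider the relatively definable sets
\begin{align*}
R&=\{(x,u)\in X_0^2: p(x)=p(u)\text{ and }x\neq u\},\\
E_0&=\{(x,u)\in X_0^2: g(x)=g(u)\},
\end{align*}
and the type-definable set $E_1$ of non-algebraic elements of $E_0$. Since $p$ and $g$ have finite fibres, elements of $R$ and $E_0$ have dimension at most $\delta$. By Lemma~\ref{l:closure}, the three sets
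\[\cl(R)\setminus R,\qquad\cl(E_0)\setminus E_0,\qquad E_0\setminus\cl(E_1)\]
are type-definable. Their elements are algebraic: by~\ref{R3} for the first two sets, and by definition for the third. By compactness all three are finite.

Remove from $X_0$ both entries of each of these finitely many pairs, and call the result $X$. Only algebraic points were removed.

\step{2}{$X$ is $\delta$-regular.}

First suppose $x\to x''\to x'$ in $(D^*)^k$, with $x,x'\in X$. Dimensions are multiples of $\delta$ and $\dim x\leq\delta$, so the dimension drops at most once. Thus $x''\equiv x$ or $x''\equiv x'$. In either case $x''\in X$.

Now let $x\to x'$ in $X^n$ with $x'_i=x'_j$. Apply~\ref{R5} in $D^*$ to the coordinates $p(x_i)$ and $p(x_j)$. We get $x\to x''\to x'$ with $p(x''_i)=p(x''_j)$ and $\dim x''\geq\dim x-\delta$. By the previous paragraph, $x''\in X^n$.

If $x''_i\neq x''_j$, then $(x''_i,x''_j)\in R$, and so $(x'_i,x'_i)\in\cl(R)\setminus R$. But then $x'_i$ would have been removed. Hence $x''_i=x''_j$, which proves~\ref{R5}.

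\step{3}{Descent to $Y=g(X)$.}

We apply Lemma~\ref{l:descent} to $g$, with $d=\delta$, $e=0$ and $E=E_0\cap X^2$. Hypothesis (a) holds as $g$ has finite fibres. Hypothesis (b) holds as $X^2$ avoids $\cl(E_0)\setminus E_0$. For (c), every element of $E$ is a specialisation of a pair in $E_1$. Such a pair has dimension $\delta$. Both its entries are non-algebraic, so it lies in $E$.

Thus $Y=g(X)$ is $\delta$-regular, and each of its points is a specialisation of a generic one. By Proposition~\ref{p:cover}, $Y$ is cofinite in $D'$. Being invariant over $N$, it is $N$-definable.
\end{proof}

\paragraph{Back to topologies.}
Since $N$ is a model, we may identify $N$-definable subsets of $Y^n$ with their traces on $Y(N)^n$. Call such a set $F$ \emph{closed} if $\cl(F)=F$.

\begin{proposition}\label{p:topology}
These closed sets make $Y(N)$ a Zariski curve, whose constructible sets are exactly the $N$-definable sets.
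\end{proposition}
\begin{proof}
Closed sets are stable under finite unions and intersections. Since $Y$ is definable, each $\cl(y)$ is closed. By Lemma~\ref{l:closure}, every closed set is a finite union of these.

By~\ref{R3}, $\cl(y)$ has Morley rank $\rk(y)$. Its proper closed subsets omit $\tp(y)$, so they have smaller rank. It follows that the sets $\cl(y)$ are exactly the irreducible closed sets. Induction on rank gives the descending chain condition. So we have Noetherian topologies.

Diagonals are closed and coordinate maps are continuous by~\ref{R1}. If $c\in Y(N)$ and $y\to y'$, then $(c,y)\to(c,y')$ by~\ref{R4}, so constants are allowed as well. This proves~\ref{Z1}.

Let $S$ be definable and non-empty. By~\ref{R3}, the definable set $\cl(S)\setminus S$ has smaller rank than $S$. By induction on rank, $S$ is constructible. So constructible sets and definable sets coincide, which gives~\ref{Z2}.

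By Proposition~\ref{p:Y}, $Y$ is irreducible, so its proper closed subsets are finite. Strong minimality bounds their size in definable families. This proves~\ref{C1}.

We claim that Krull dimension equals Morley rank. We saw that rank drops along chains of irreducible closed sets. Conversely, let $\rk(y)=r>0$, with $y_1$ non-algebraic, say. The fibre of $\cl(y)$ over $y_1$ has rank $r-1$. By definability of rank in strongly minimal sets, so has the fibre over some point of $Y(N)$. Hence $\cl(y)$ has an irreducible closed subset of rank $r-1$, and the claim follows by induction.

Last, let $\cl(y')$ be a component of $\cl(y)\cap\{y_i=y_j\}$. By~\ref{R5} there is $y''$ with $y\to y''\to y'$, $y''_i=y''_j$, and $\rk(y'')\geq\rk(y)-1$. By maximality, $\cl(y')=\cl(y'')$. This proves~\ref{C2}.
\end{proof}

This completes the proof of Theorem~\ref{t:curve}.

\subsection{The trichotomy}\label{s:trichotomy}

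\begin{theorem}\label{t:trichotomy}
Let $D$ be a strongly minimal set definable in $\bM$. If $D$ is not locally modular, then it is non-orthogonal to a definable, pure, algebraically closed field.
\end{theorem}
\begin{proof}
The set $D$ is non-trivial. Take $N$ and $Y$ as in Theorem~\ref{t:curve}, with $N$ sufficiently saturated. In the language of closed sets, $Y(N)\preceq Y$. By stability, every subset of $Y^n$ definable in $\bM$ is definable in that language, with parameters from $Y$. Since $Y$ is non-orthogonal to $D$, the Zariski curve $Y(N)$ is not locally modular.

By Fact~\ref{f:HZ}, there is a $Y$-internal, $N$-definable, algebraically closed field $\bK$ such that all $N$-definable subsets of its powers are constructible. By stability again, any definable subset of $\bK^n$ is a fibre of an $N$-definable subset of some $\bK^{n+m}$. So $\bK$ is pure, and in particular strongly minimal. Being $Y$-internal, it is non-orthogonal to $Y$, hence to $D$.
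\end{proof}

\subsection{Fields, groups, Lie rings}\label{s:groups}

\begin{theorem}\label{t:groups}
Work in a Zariski structure.
\begin{enumerate}[(i)]
\item Every infinite definable field is a pure algebraically closed field. Two such fields are either orthogonal or definably isomorphic.
\item Every connected definable group $G$ has a definable, nilpotent, normal subgroup $F$ such that, definably,
\[G/F\simeq L_1\times\dots\times L_r,\]
where the $L_j$ are connected algebraic groups over pairwise orthogonal, definable, algebraically closed fields.
\item Every infinite simple definable group is definably isomorphic to an algebraic group over a definable algebraically closed field.
\end{enumerate}
\end{theorem}

We argue in $\bM$ first. By a \emph{chief factor} of a connected group $G$ we mean a quotient $A/B$, where $B<A$ are definable, connected, normal subgroups of $G$ with no other such subgroup between them.

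\begin{proposition}\label{p:chief}
Let $V$ be a chief factor of a connected definable group $G$, and suppose $H=G/C_G(V)$ is non-trivial. Then the generic type of $V$ is non-orthogonal to a pure algebraically closed field. For any such field $\bK$, there is a finite, $G$-invariant subgroup $V_0<V$ such that $V/V_0$ and $H$ are $\bK$-internal.
\end{proposition}
\begin{proof}
By Fact~\ref{f:groups}(i), and up to translation, $V$ contains an indecomposable strongly minimal set $D$ with $1\in D$. The $G$-conjugates of $D$ generate an infinite, definable, connected, $G$-invariant subgroup, which must be $V$. So $V$ is $D$-internal.

By the descending chain condition, an element of $H$ is determined by its effect on some fixed finite tuple from $V$. Hence $H$ is $D$-internal too. Now $V\rtimes H$ is connected, non-abelian and $D$-internal. By Fact~\ref{f:groups}(ii), $D$ is not locally modular. By Theorem~\ref{t:trichotomy}, $D$ is non-orthogonal to a pure field. Over suitable parameters every element of $V$ is algebraic over that field, which proves the first claim.

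Let $\bK$ be as in the statement. By Fact~\ref{f:groups}(iii), $V/V_0$ is $\bK$-internal for some proper, definable, normal $V_0$. The intersection of the $G$-conjugates of $V_0$ is a finite subintersection, so it has the same property. We may thus take $V_0$ to be $G$-invariant. It is then finite, since $V$ is a chief factor.

If $h\in H$ centralises $V/V_0$, then $[h,v]$ takes finitely many values for $v\in V$. So $C_V(h)$ has finite index in $V$, and $h=1$ by connectedness. Thus $H$ acts faithfully on $V/V_0$, and as above it is $\bK$-internal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:groups}]\leavevmode
\begin{enumerate}[(i)]
\item Let $\bL$ be an infinite definable field. Apply Proposition~\ref{p:chief} to the connected group $\bL_+\rtimes\bL^\times$ and its chief factor $\bL_+$. A finite $\bL^\times$-invariant subgroup of $\bL_+$ is trivial. So $\bL$ is non-orthogonal to some pure field $\bK$, and is internal to any such $\bK$. By Fact~\ref{f:groups}(iv), $\bL\simeq\bK$ definably. Both claims follow.

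\item Take a series $1=G_0<\dots<G_n=G$ whose quotients $V_i=G_i/G_{i-1}$ are chief factors. Let $F=\bigcap_iC_G(V_i)$. The subgroups $F\cap G_i$ form a central series of $F$, so $F$ is nilpotent.

The group $G/F$ embeds definably into $\prod_iG/C_G(V_i)$. By Proposition~\ref{p:chief}, each non-trivial factor is internal to a pure field. Collect the factors according to the definable isomorphism type of that field, and let $L_j$ be the image of $G$ in the $j$-th block. Then $G/F\leq L_1\times\dots\times L_r$, where $L_j$ is infinite, connected and $\bK_j$-internal. By (i), the fields $\bK_j$ are pairwise orthogonal.

The coordinates of a generic element of $G/F$ are generic in the $L_j$, and independent by orthogonality. So $G/F$ contains a generic element of the connected group $L_1\times\dots\times L_r$, and equality holds. Each $L_j$ is algebraic by Fact~\ref{f:groups}(iv).

\item An infinite simple group is connected and not nilpotent. In $\bM$ it still has no proper, non-trivial, definable normal subgroup. So in (ii) we have $F=1$ and $r=1$.
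\end{enumerate}
It remains to return from $\bM$ to $M$. Theorem~\ref{t:trichotomy} and the above provide finitely many formulas defining fields, correspondences, subgroups, algebraic groups and isomorphisms. That they do so is a first-order condition on their parameters. If the initial data are definable in $M$, these parameters can therefore be found in $M$. The resulting fields are pure by (i), and purity descends to $M$ by elementarity.
\end{proof}

The main theorem is now proved. We end with the Lie-Chevalley correspondence asked for in \cite{DT24}, in the semisimple case.

\begin{corollary*}
Let $G$ be a connected group definable in a Zariski structure, with no infinite abelian normal subgroup. Then there is a definable Lie ring $\fg$ with $\rk\fg=\rk G$, on which $G$ acts definably by automorphisms with kernel $Z(G)$. There is also an increasing, $G$-equivariant, rank-preserving map from definable connected subgroups of $G$ to definable subrings of $\fg$. It takes normal subgroups to ideals.
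\end{corollary*}
\begin{proof}
An infinite nilpotent group of finite Morley rank has infinite centre. So definable, nilpotent, normal subgroups of $G$ are finite, hence central. The subgroup $F$ constructed above contains $Z(G)$, so $F=Z(G)$. It follows that the $L_j$ are centreless semisimple algebraic groups.

Take $\fg=\bigoplus_j\Lie(L_j)$ with the adjoint action. Ranks agree because pure fields have Morley rank $1$. By the orthogonality argument in (ii), a definable connected subgroup of $G$ has image $\prod_jH_j$ in $G/F$. By purity each $H_j$ is a closed subgroup of $L_j$. Send the subgroup to $\bigoplus_j\Lie(H_j)$.
\end{proof}

\begin{remarks}\leavevmode
\begin{itemize}
\item In positive characteristic, $\fg$ depends on the algebraic structure chosen on the $L_j$, because of inseparable isogenies.
\item By Theorem~\ref{t:groups}(i), no field definable in a Zariski structure has an infinite, proper, definable additive or multiplicative subgroup.
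\item By Theorem~\ref{t:trichotomy}, the strongly minimal sets of \cite{Hru93} carry no Zariski structure whose constructible sets are their definable sets, however singular it is allowed to be.
\end{itemize}
\end{remarks}

\section{Appendix: questions}\label{S:questions}

\subsection*{Zariski structures}

Theorem~\ref{t:generic} concerns generic points only, and Theorem~\ref{t:curve} builds a new topology at the others.

\begin{question}
In a Zariski structure, does every irreducible closed set have a dense open subset which is presmooth for the given topologies?
\end{question}

Semicontinuity drives all of \S~\ref{s:generic}, and we see no substitute for it.

\begin{question}
Keep only the generic equality in~\ref{Z4}. Are infinite simple definable groups still algebraic?
\end{question}

\subsection*{Groups and Lie rings}

Theorem~\ref{t:groups} says nothing about the nilpotent subgroup $F$, nor about the way it is glued to the $L_j$.

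\begin{question}
Let $G$ be any connected group definable in a Zariski structure. Can one attach to $G/Z(G)$ a definable Lie ring, in a way which extends the construction above and agrees with the usual one for algebraic groups?
\end{question}

\begin{thebibliography}{CHY24}
\small

\bibitem[BN94]{BN94} A.~Borovik and A.~Nesin. \emph{Groups of finite Morley rank}. Oxford Logic Guides 26. Oxford University Press, 1994.

\bibitem[Cas24]{Cas24} B.~Castle. Zilber's restricted trichotomy in characteristic zero. \emph{J. Amer. Math. Soc.} 37 (2024).

\bibitem[CHY24]{CHY24} B.~Castle, A.~Hasson and J.~Ye. Zilber's trichotomy in Hausdorff geometric structures. arXiv:2405.02209.

\bibitem[DT24]{DT24} A.~Deloro and J.~Tindzogho Ntsiri. Simple Lie rings of Morley rank 4 (The Spanish Inquisition). \emph{J. Algebra} 651 (2024), 243--280.

\bibitem[EZ23]{EZ23} U.~Efem and B.~Zilber. On the theory of specialisations of regular covers of Zariski structures. arXiv:2302.08542.

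\bibitem[HP87]{HP87} E.~Hrushovski and A.~Pillay. Weakly normal groups. \emph{Logic Colloquium '85}. North-Holland, 1987, 233--244.

\bibitem[Hru93]{Hru93} E.~Hrushovski. A new strongly minimal set. \emph{Ann. Pure Appl. Logic} 62 (1993), 147--166.

\bibitem[Hru96]{Hru96} E.~Hrushovski. The Mordell-Lang conjecture for function fields. \emph{J. Amer. Math. Soc.} 9 (1996), 667--690.

\bibitem[HZ93]{HZ93} E.~Hrushovski and B.~Zilber. Zariski geometries. \emph{Bull. Amer. Math. Soc.} 28 (1993), 315--323.

\bibitem[HZ96]{HZ96} E.~Hrushovski and B.~Zilber. Zariski geometries. \emph{J. Amer. Math. Soc.} 9 (1996), 1--56.

\bibitem[Jun99]{Jun99} M.~Junker. Completeness in Zariski groups. \emph{Israel J. Math.} 109 (1999), 273--298.

\bibitem[Kan15]{Kan15} K.~Kangas. Finding a field in a Zariski-like structure. arXiv:1502.03225.

\bibitem[Mar98]{Mar98} D.~Marker. Zariski geometries. \emph{Model theory and algebraic geometry}. Lecture Notes in Math. 1696. Springer, 1998, 107--128.

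\bibitem[Pil96]{Pil96} A.~Pillay. \emph{Geometric stability theory}. Oxford Logic Guides 32. Oxford University Press, 1996.

\bibitem[Poi01]{Poi01} B.~Poizat. \emph{Stable groups}. Mathematical Surveys and Monographs 87. American Mathematical Society, 2001.

\bibitem[Ten26]{Ten26} K.~Tent. From the Cherlin-Zilber conjecture via sharply 2-transitive groups to the Burnside problem. arXiv:2606.18207.

\bibitem[Wag97]{Wag97} F.~Wagner. \emph{Stable groups}. London Math. Soc. Lecture Note Series 240. Cambridge University Press, 1997.

\bibitem[Wei55]{Wei55} A.~Weil. On algebraic groups of transformations. \emph{Amer. J. Math.} 77 (1955), 355--391.

\bibitem[Zil10]{Zil10} B.~Zilber. \emph{Zariski geometries: geometry from the logician's point of view}. London Math. Soc. Lecture Note Series 360. Cambridge University Press, 2010.

\end{thebibliography}

\end{document}
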